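\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\de}{\partial}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Existence and Crossing Symmetry of Correlators\\
in Timelike Liouville Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Timelike Liouville theory has central charge $c\le 1$, and at $c=1$ it is a
candidate worldsheet description of closed string tachyon condensation. Its
correlators are defined by integrating structure constants against conformal
blocks. We prove that for every $c\le1$, any number of insertions and
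arbitrary complex momenta, these integrals converge on the sphere and give one
real analytic function, independent of the ordering of the operators. The
torus one point function is shown to be modular covariant. Earlier proofs of
crossing concern four insertions and special ranges of $c$. In particular, the
three point function proposed by Strominger and Takayanagi extends to a local
system of all sphere correlators.
\end{abstract}

\section{Introduction}

It is an old question whether a closed string tachyon rolling in time is
described by an exact conformal field theory. The natural candidate is
timelike Liouville theory, whose action on a flat worldsheet is
\begin{equation}
S=\frac1{4\pi}\int d^2\sigma\left(-(\de X^0)^2+4\pi\mu e^{2\beta X^0}\right).
\label{action}
\end{equation}
Its central charge is $c=1-6Q^2$ with $Q=\beta-1/\beta$, and the dilaton is
constant when $\beta=1$. Because of the sign of the kinetic term, the
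correlators have to be specified by other means. Strominger and Takayanagi
\cite{ST} obtained two and three point functions by continuation from the
spacelike theory. They had to assume that the CFT exists. They also doubted
their three point function, since it is nonzero when one weight vanishes and
the other two differ.

Structure constants for all real $\beta$ were found in \cite{Sch,Za05,KP}, and
this behavior is now attributed to a field of weight zero which is not the
identity \cite{Za05,HMW}. Ribault and Santachiara \cite{RS} then supplied a
contour for the intermediate momentum and checked crossing numerically. Four
point crossing has since been derived in three regimes. Gavrylenko and
Santachiara \cite{GS} treated $c=1$ with isomonodromic tau functions.
Roussillon and Tsiares \cite{RT} treated rational $\beta^2$, including the
torus one point function, using kernels that solve the shift relations. Most
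recently Cai, Jin, Sun, Wu and Zhuang \cite{CLE} treated $0<c<1$ through
conformal loop ensembles, and announced extensions to $c>-2$ and to higher
genus. There are also rigorous computations from the functional integral at
special charges or couplings \cite{Ch}. For irrational $\beta^2$ the general
crossing kernel is not established (see \cite{RiT,Ro}).

In this paper we prove the following for \emph{every} $\beta>0$ and
\emph{arbitrary complex} external momenta.
\begin{itemize}
\item[(i)] For each $n\ge3$ the $n$ point integral (\ref{Gn}) converges
absolutely for radially ordered points. Its $n!$ orderings are restrictions of
a single function of $n$ distinct points, which is real analytic, M\"obius
covariant and entire in the momenta.
\item[(ii)] The torus one point function converges on the upper half plane and
is modular covariant.
\end{itemize}
To our knowledge (i) is new for $n\ge5$ at every $c\le1$, including the string
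background $c=1$. For irrational $\beta^2$, so are the case $n=4$, $c<0$ and
statement (ii).

In section 2 we bound the conformal blocks at large intermediate momenta,
starting from their expansion in Young diagrams \cite{AGT,AFLT}. The mechanism
is positivity of a logarithmic energy, as in the work of Nekrasov and Okounkov
\cite{NO}. Convergence of such sums at fixed momenta was studied by Le Floch
\cite{LF}. In section 3 we use a degenerate field, in the manner of Teschner
\cite{Te}, to shift the external momenta in an identity between blocks. In
section 4 we start from momenta at which crossing is a Fourier transformation
and shift them to a dense set.\footnote{Density at irrational $\beta^2$ is also
used in \cite{CLE}, there for degenerate momenta.} The correlator is continuous
in the momenta, so a kernel is never needed outside this set. Sections 5 and 6
deduce (ii) and (i).

\section{The Conformal Block Expansion}

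In this section we define the correlators and show that the definition
converges. A primary of momentum $P$ has left and right weights
$\Delta(P)=P^2-Q^2/4$. At $\beta=1$ the operator $e^{-i\omega X^0}$ has
$P=i\omega/2$. Let $U(x)=\Upsilon_\beta(\frac\beta2+\frac1{2\beta}+x)$. This is
an even entire function with only real zeros, given near the imaginary axis by
\begin{equation}
\log U(x)=\int_0^\infty\frac{dt}{t}\left[x^2e^{-2t}
-\frac{\sinh^2xt}{\sinh(\beta t)\sinh(t/\beta)}\right].
\label{U}
\end{equation}
With $\gamma(x)=\Gamma(x)/\Gamma(1-x)$ it obeys
\begin{equation}
U(x+b/2)=b^{-2bx}\,\gamma(\tfrac12+bx)\,U(x-b/2),\qquad b=\beta^{\pm1}.
\label{shift}
\end{equation}
The three and two point constants are
\begin{equation}
C(P_1,P_2,P_3)=\prod_{\pm,\pm}U(P_1\pm P_2\pm P_3),\qquad
B(P)=\prod_\pm U(2P\pm Q/2).
\end{equation}

Let $\cF(z)=\langle a_L|V_{m_L}(z_L)\cdots V_{m_1}(z_1)|a_0\rangle$ be the
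Virasoro block with momentum $a_k$ propagating between $z_k$ and $z_{k+1}$,
normalized to have leading coefficient one. For the $n$ point function we put
the vacuum at both ends, so that $L=n$, $a_0=a_n=Q/2$, $a_1=P_1$,
$a_{n-1}=P_n$ and $m_k=\pm P_k$. The block does not depend on these signs. For
$|z_1|<\dots<|z_n|$ the prescription of \cite{RS} reads
\begin{equation}
G_n=\int_{\cL^{n-3}}\prod_{k=2}^{n-2}\frac{da_k}{B(a_k)}\,
\prod_{k=2}^{n-1}C(a_{k-1},P_k,a_k)\;\cF(z)\cF(\bar z),\qquad \cL=\R+\frac i2.
\label{Gn}
\end{equation}
In $\cF(\bar z)$ the positions and the branches of their logarithms are
conjugated, but the momenta are not.

We use the expansion of $\cF$ conjectured in \cite{AGT} and proved in
\cite{AFLT}. Attach to each $a_k$ a pair of Young diagrams $Y^k=(Y^k_+,Y^k_-)$,
with $Y^0$ and $Y^L$ empty. For a box $\square=(r,s)$ let
$\mathrm{arm}_Y(\square)$ be the length of row $r$ of $Y$ minus $s$, and
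$\mathrm{leg}_Y(\square)$ the length of column $s$ minus $r$. Let $W_{kl}$ be
the list of $2|Y^k|$ numbers
\begin{equation}
\xi=\sigma a_k-\sigma'a_l
-\beta\bigl(\mathrm{leg}_{Y^l_{\sigma'}}(\square)+\tfrac12\bigr)
-\beta^{-1}\bigl(\mathrm{arm}_{Y^k_\sigma}(\square)+\tfrac12\bigr),
\qquad \sigma,\sigma'=\pm,\quad\square\in Y^k_\sigma,
\label{xi}
\end{equation}
and set $\cN_m(k,l)=\prod_{W_{kl}}(m+\xi)\prod_{W_{lk}}(m-\xi)$. Then, as a
power series,
\begin{align}
\cF(z)={}&\prod_{k=1}^Lz_k^{\Delta(a_k)-\Delta(a_{k-1})-\Delta(m_k)}
\prod_{k<l}\Bigl(1-\frac{z_k}{z_l}\Bigr)^{2(\frac Q2-m_k)(\frac Q2+m_l)}
\sum_YZ_Y\prod_{k=1}^{L-1}\Bigl(\frac{z_k}{z_{k+1}}\Bigr)^{|Y^k|},\nonumber\\
Z_Y={}&\prod_{k=1}^L\cN_{m_k}(k-1,k)\Big/\prod_{k=1}^{L-1}\cN_{Q/2}(k,k).
\label{agt}
\end{align}
We also need the character formula for these weights \cite{NY}. For
$\square\in Y^k_\sigma$ put
$a_\square=\sigma a_k+\beta(r-\frac12)-\beta^{-1}(s-\frac12)$. For real $a_k$
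and $t$,
\begin{gather}
\sum_{W_{kl}}e^{it\xi}+\sum_{W_{lk}}e^{-it\xi}
=v_kw_l+w_k\bar v_l-\varrho\,v_k\bar v_l,\label{char}\\
w_k=2\cos a_kt,\qquad v_k=\sum_{\square\in Y^k}e^{ita_\square},\qquad
\varrho=4\sin\frac{\beta t}2\,\sin\frac t{2\beta}.\nonumber
\end{gather}

Let $\beta>0$, $m_k$, $a_0$ and $a_L$ range over compact sets, and let
$\Im a_k$ range over a compact subset of $(0,\infty)$ for $0<k<L$. Write
$p_k=\Re a_k$ and $N=\sum_k|Y^k|$. We claim that for each $\epsilon>0$,
uniformly in the $p_k$ and the diagrams,
\begin{equation}
\log|Z_Y|\le\sum_{k=1}^LE(p_{k-1},p_k)+\epsilon\Bigl(N+\sum_kp_k^2\Bigr)
+O_\epsilon(1),
\label{bound}
\end{equation}
where, with $h(x)=x^2\log|x|$,
\begin{equation}
E(p,p')=2\int_0^\infty\frac{dt}{t^3}(\cos pt-\cos p't)^2
=\tfrac12h(2p)+\tfrac12h(2p')-h(p+p')-h(p-p').
\label{E}
\end{equation}
The integral is evaluated by integrating twice by parts. Note that $E$ is
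continuous and homogeneous of degree two.

The first step is to smooth the product $Z_Y$. It has $4N$ factors in the
numerator and $4N$ in the denominator, each of the form $m\pm\xi$ with $m$ and
$\Im\xi$ bounded. Put $x=\Re\xi$ and fix $\delta\ge1$. A numerator factor has
modulus at most $|x+i\delta|\,(1+O(1)/(1+|x|))$. A denominator factor stays
away from zero, since its modulus is at least $\min(\beta,1/\beta)$ if
$\sigma=\sigma'$ and its imaginary part is $\pm2\Im a_k$ otherwise. Its inverse
therefore has modulus at most $|x+i\delta|^{-1}(1+O_\delta(1)/(1+|x|))$.

Arm and leg enter (\ref{xi}) with the same sign, which is special to $c\le1$.
At fixed $k,l,\sigma,\sigma'$, each step along a row or down a column thus
increases $x$ by at least $\min(\beta,1/\beta)$. The sum of $1/(1+|x|)$ over
one row or column is then $O(\log(N+2))$, whatever the $p_k$ are. Every box has
$rs\le N$, so each diagram is covered by its first $\sqrt N$ rows and first
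$\sqrt N$ columns. Hence replacing every factor by $|x+i\delta|$ costs at most
$O_\delta(\sqrt N\log(N+2))$ in $\log|Z_Y|$. Using
$\log|x+i\delta|=\log\delta+\int_0^\infty(1-\cos xt)e^{-\delta t}dt/t$ we find
\begin{equation}
\log|Z_Y|\le-\int_0^\infty\frac{dt}te^{-\delta t}\chi(t)
+O_\delta\bigl(\sqrt N\log(N+2)\bigr),\qquad
\chi=\sum_{\rm num}\cos xt-\sum_{\rm den}\cos xt .
\label{smooth}
\end{equation}

The second step is to complete a square. Apply (\ref{char}) with $a_k$ replaced
by $p_k$. Since $v_0=v_L=0$,
\begin{equation}
\chi=\sum_{k=1}^L\Bigl[\frac\varrho2|v_k-v_{k-1}|^2
-(w_k-w_{k-1})\Re(v_k-v_{k-1})\Bigr]
\ \ge\ -\sum_{k=1}^L\frac{(w_k-w_{k-1})^2}{2\varrho}
\end{equation}
wherever $\varrho>0$. Choose $t_0$ so that $\varrho\ge t^2/(1+\epsilon)$ for
$0<t\le t_0$. This range contributes at most $(1+\epsilon)\sum E$ to
(\ref{smooth}). Since $|\chi|\le8N$, the range $t>t_0$ contributes at most
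$8Ne^{-\delta t_0}/\delta t_0$, which is below $\epsilon N$ for a large fixed
$\delta$. After rescaling $\epsilon$ this proves (\ref{bound}).

At a vacuum end $a_1=P_1$ is bounded but may be real. Choose $m_1=-a_1$. Then
\begin{equation}
\cN_{m_1}(0,1)=\prod_{\square\in Y^1}\bigl((a_\square+a_1)^2-Q^2/4\bigr),
\end{equation}
and the corner box of $Y^1_-$ gives a zero. So for generic $a_1$ only terms
with $Y^1_-$ empty occur. In those terms this product cancels, up to sign, the
factors of $\cN_{Q/2}(1,1)$ with $\sigma\ne\sigma'$. The reduced formula holds
for all $a_1$ by continuity. The values of $x$ in a cancelling pair differ by a
bounded amount, so the first step is unaffected. The choice $m_L=a_{L-1}$ does
the same at the other end. Thus (\ref{bound}) holds with vacuum ends for all
complex $P_1$ and $P_n$.

There are $e^{O(\sqrt N)}$ terms of order $N$. It follows that (\ref{agt})
converges for $|z_1|<\dots<|z_L|$, and that locally uniformly
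\begin{equation}
|\cF(z)|\le \exp\Bigl(\sum E+\epsilon\sum p_k^2+O_\epsilon(1)\Bigr)
\prod_k|z_k/z_{k+1}|^{p_k^2},
\label{Fbound}
\end{equation}
where the product runs over the unbounded momenta.

The structure constants compensate the factor $e^{\sum E}$ exactly. Iterating
(\ref{shift}), with $\gamma(u)=\Gamma(u)^2\sin(\pi u)/\pi$ and Stirling's
formula, gives in any closed horizontal strip
\begin{equation}
\log|U(x)|\le h(\Re x)-\tfrac32(\Re x)^2+O\bigl(1+|x|\log(2+|x|)\bigr),
\label{Uas}
\end{equation}
with equality if the strip avoids the real axis. The quadratic terms cancel in
(\ref{Gn}), and comparison with (\ref{E}) gives
\begin{equation}
\Bigl|\prod C\Big/\prod B\Bigr|\le
\exp\Bigl(-2\sum E+\epsilon\sum p_k^2+O_\epsilon(1)\Bigr).
\label{Cbound}
\end{equation}
The integrand of (\ref{Gn}) therefore has Gaussian decay, locally uniformly in
all parameters. So $G_n$ is real analytic in the ordered points, entire in the
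$P_k$ and jointly continuous in $\beta$ and the other variables. By Cauchy's
theorem $\cL$ may be replaced by any horizontal line in the upper half plane.

\section{The Degenerate Field}

In this section we show that a linear relation among four point blocks implies
another one at shifted external momenta. The fusion formulas involved are
standard \cite{BPZ,Te}. What we must prove is that they can be applied under an
integral over the intermediate momentum.

Place $P_1,\dots,P_4$ at $0,z,1,\infty$. Let $\cS_P(z)$ be the $s$-channel
block, which is the case $L=2$ above, and let
$D_s(P)=C(P_1,P_2,P)C(P,P_3,P_4)/B(P)$. The $t$-channel quantities $\cT_R(z)$
and $D_t(R)$ are obtained by $P_1\leftrightarrow P_3$ and $z\to1-z$.
Intermediate momenta always lie in the upper half plane. Since
$2E(0,p)=p^2\log16$, the bounds above become
\begin{equation}
|\cS_P(z)|\le|16z|^{p^2}e^{o(p^2)},\qquad |D_s(P)|\le16^{-2p^2}e^{o(p^2)},
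\qquad p=\Re P\to\pm\infty.
\label{4bound}
\end{equation}
By M\"obius covariance, the permutations $(12)(34)$ and $(14)(23)$ multiply all
the $\cS_P$ and $\cT_R$ by common powers of $z$ and $1-z$. They therefore
preserve linear relations among blocks, and they leave $D_s$ and $D_t$
unchanged.

Fix $b=\beta^{\pm1}$. The degenerate field of weight $\Delta_b=3b^2/4-1/2$
fuses a momentum $a$ into $a+\sigma b/2$, $\sigma=\pm$, with exponent
$\rho_\sigma(a)=(1-b^2)/2+\sigma ba$. Insert it at $y$, with $a,a',a''$ at
$0,1,\infty$. The blocks are then hypergeometric. On $0<y<1$ the one behaving
as $y^{\rho_\sigma(a)}$ is a combination of those behaving as
$(1-y)^{\rho_{\sigma'}(a')}$, with coefficients
\begin{equation}
M_{\sigma\sigma'}(a,a';a'')=\frac{\Gamma(1+2\sigma ba)\,\Gamma(-2\sigma'ba')}
{\prod_\pm\Gamma(\frac12+\sigma ba-\sigma'ba'\pm ba'')}.
\label{M}
\end{equation}
Now take real momenta $r_1,r_2,P_3,P_4$ at $0,z,1,\infty$, with weights
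$\Delta_i$ and with $2br_1,2br_2\notin\Z$. Five point blocks with the
degenerate field at $y$ satisfy, order by order in any channel \cite{BPZ},
\begin{multline}
\Bigl[\frac1{b^2}\de_y^2+\Bigl(\frac1y+\frac1{y-1}\Bigr)\de_y
-\frac{z(z-1)}{y(y-1)(y-z)}\de_z\Bigr]\Psi\\
=\Bigl[\frac{\Delta_1}{y^2}+\frac{\Delta_2}{(y-z)^2}+\frac{\Delta_3}{(y-1)^2}
+\frac{\Delta_4-\Delta_1-\Delta_2-\Delta_3-\Delta_b}{y(y-1)}\Bigr]\Psi .
\label{bpz}
\end{multline}

We regard (\ref{bpz}) as an evolution in $y$. In the local coordinate
$\zeta=y$ or $\zeta=z-y$ it has the form
\begin{equation}
(\zeta\de_\zeta-\rho_+)(\zeta\de_\zeta-\rho_-)\Psi
=\zeta\,(A_1\de_z+A_2\,\zeta\de_\zeta+A_3)\Psi ,
\label{local}
\end{equation}
with $A_i$ holomorphic for $|\zeta|\le\ell$ and $z$ in a closed disc. Substitute
$\Psi=\zeta^{\rho_\pm}\sum_k\psi_k(z)\zeta^k$. Then
$k(k\pm(\rho_+-\rho_-))\psi_k$ is a sum over $j<k$ of $\de_z\psi_j$ and
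$(j+1)\psi_j$, with coefficients $O(\ell^{j-k})$. At step $k$ shrink the radius
of the disc by $\epsilon k^{-3/2}$, and let $u_k$ be the supremum of
$\ell^k|\psi_k|$ on the new disc. Cauchy's estimate for $\de_z$ gives
\begin{equation}
u_k\le O_\epsilon(k^{-1/2})\sum_{j<k}u_j,\qquad\text{so that}\qquad
u_k\le u_0\,e^{O_\epsilon(\sqrt k)}.
\label{ck}
\end{equation}
As $\epsilon$ is arbitrary, the series converges for $|\zeta|<\ell$ on the whole
open disc. It depends linearly on $\psi_0$, and continuously for locally
uniform convergence. The same argument applies at a regular point, with
$\psi_0$ and $\psi_1$ as data. Solutions therefore continue along any path in
$y$ that avoids the singularities, with no loss of domain in $z$.

Fix a sign $\sigma_1$. For $\psi$ analytic on $(0,1)$ we obtain analytic
solutions on $0<y<z<1$, specified by their leading terms
\begin{equation}
\Phi[\psi]\sim y^{\rho_{\sigma_1}(r_1)}\psi(z),\qquad
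\Phi_{\sigma_2}'[\psi]\sim(z-y)^{\rho_{\sigma_2}(r_2)}\psi(z).
\end{equation}
Let unprimed and primed blocks have the external momenta
\begin{equation}
(r_1+\sigma_1b/2,\ r_2,\ P_3,\ P_4)\qquad\text{and}\qquad
(r_1,\ r_2+\sigma_2b/2,\ P_3,\ P_4)
\end{equation}
respectively. We claim that
\begin{equation}
\Phi[\cS_P]=\sum_{\sigma_2}\Phi'_{\sigma_2}\bigl[f(P)\cS'_P\bigr],\qquad
\Phi[\cT_R]=\sum_{\sigma_2}\Phi'_{\sigma_2}
\Bigl[\sum_{R'}g(R,R')\cT'_{R'}\Bigr],
\label{transport}
\end{equation}
where $R'=R+\sigma b/2$ takes two values and
\begin{equation}
f(P)=M_{\sigma_1\sigma_2}(r_1,r_2;P),\qquad
g(R,R')=M_{\sigma_1\sigma}(r_1,R;P_4)\,M_{-\sigma,\sigma_2}(R',r_2;P_3).
\end{equation}
By analyticity it suffices to check the first relation near $z=0$ and the
second near $z=1$.

For the first, use the variables $y/z$ and $z$. The equation then contains
$z\de_z$ with coefficients holomorphic at $z=0$. After a common power of $z$ is
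removed, (\ref{ck}) shows that both sides are holomorphic in a disc around
$z=0$. The recursion has a unique solution, so their Taylor coefficients are
those of the five point blocks with the same leading behavior. By the Ward
identities, each coefficient is one and the same differential operator applied
to a hypergeometric block with momenta $r_1,r_2,P$. The relation then follows
from (\ref{M}) term by term.

For the second, put $x=1-z$ and $v=1-y$. In the same way $\Phi[\cT_R]$ is a
power of $x$ times a function holomorphic on the universal cover of the region
$|x|<|v|<1/2$. Its Taylor coefficients in $x$ come from the hypergeometric
block with momenta $r_1,R,P_4$. Term by term it is therefore
$\sum_\sigma M_{\sigma_1\sigma}(r_1,R;P_4)\Psi_\sigma$, where $\Psi_\sigma$ is
the five point block with the degenerate field between the intermediate momenta
$R$ and $R'$. Up to a prefactor, $\Psi_\sigma$ is a double power series in
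$x/v$ and $v$.

Since $\Im R>0$, the two terms have different monodromies around $v=0$. Each is
thus a linear combination of $\Phi[\cT_R]$ and its continuation around $v=0$,
and so each double series converges in $|x|<|v|<1/2$. We may then regroup it in
powers of $x$ at fixed $v/x$. The coefficients now come from the hypergeometric
block with momenta $R',r_2,P_3$. Continuing to $v/x=1$ as in the first case
gives the second factor of $g$. All powers are taken on $0<x<v<1$, so no phases
occur. This proves (\ref{transport}).

Now apply the continuous map $\Phi$ to a linear relation among the $\cS_P$ and
$\cT_R$. The two exponents at $y=z$ do not differ by an integer, so the terms
with $\sigma_2=\pm$ vanish separately. Hence \emph{the relation remains true
after the substitution}
\begin{equation}
\cS_P\to f(P)\,\cS'_P,\qquad \cT_R\to\sum_{R'}g(R,R')\,\cT'_{R'} .
\label{sub}
\end{equation}
The relation may contain integrals, provided that they converge absolutely and
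locally uniformly for complex $z$ near $(0,1)$, both before the substitution
and after it for either $\sigma_2$.

The permutation $(12)(34)$ gives a reverse substitution, from primed to
unprimed blocks, with coefficients
\begin{equation}
\check f(P)=M_{\sigma_2\sigma_1}(r_2,r_1;P),\qquad
\check g(R',R)=M_{\sigma_2,-\sigma}(r_2,R';P_3)\,M_{\sigma\sigma_1}(R,r_1;P_4).
\end{equation}
To compare the two, let $\nu_\sigma(a)=b^{-4\sigma ba}\gamma(1+2\sigma ba)$.
From (\ref{shift}) one finds
\begin{gather}
\frac{C(a+\sigma b/2,a',a'')}{\nu_\sigma(a)}\,M_{\sigma\sigma'}(a,a';a'')
=\frac{C(a,a'+\sigma'b/2,a'')}{\nu_{\sigma'}(a')}\,M_{\sigma'\sigma}(a',a;a''),
\label{Cshift}\\
\nu_\sigma(R)B(R)=\nu_{-\sigma}(R')B(R').
\label{Bshift}
\end{gather}
Use (\ref{Cshift}) once in the $s$-channel. In the $t$-channel use it for each
factor of $g$, and then use (\ref{Bshift}). The result is
\begin{equation}
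D_s(P)f(P)=\kappa\,D_s'(P)\check f(P),\qquad
D_t(R)\,g(R,R')=\kappa\,D_t'(R')\,\check g(R',R),
\label{adj}
\end{equation}
with the same nonzero constant $\kappa=\nu_{\sigma_1}(r_1)/\nu_{\sigma_2}(r_2)$
in both channels. A composition of such substitutions again has the form
(\ref{sub}), with finitely many real values of $R'-R$, and again obeys
(\ref{adj}) for some $\kappa\ne0$.

\section{The Four Point Function}

In this section we prove that
\begin{equation}
G^s(z)=\int_\cL dP\,D_s(P)\cS_P(z)\cS_P(\bar z)\qquad\text{and}\qquad
G^t(z)=\int_\cL dR\,D_t(R)\cT_R(z)\cT_R(\bar z)
\end{equation}
are equal. Until the last step we take $\beta^2$ irrational.

Call a meromorphic function on $\mathbb C$ \emph{tame} if it is holomorphic in
the upper half plane and bounded by $e^{o((\Re P)^2)}$ in each closed
horizontal strip there. Tame functions form a ring which is stable under real
translations. By Stirling's formula it contains $f$, $1/f$, $g$ and their
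reverse counterparts. Call a kernel \emph{admissible} if it is a finite sum
\begin{equation}
K(P,R)=16^{P^2-R^2}e^{2\pi iPR}\sum_j\varphi_j(P)\,\psi_j(R)
\label{adm}
\end{equation}
with $\varphi_j$ and $\psi_j$ tame. We shall look for admissible $K$ and
$\tilde K$ such that
\begin{gather}
\cS_P=\int_\cL dR\,K(P,R)\,\cT_R,\qquad
\cT_R=\int_\cL dP\,\tilde K(R,P)\,\cS_P,\label{fus}\\
D_s(P)K(P,R)=D_t(R)\tilde K(R,P).\label{sym}
\end{gather}
By (\ref{4bound}), integrals of admissible kernels against blocks converge
absolutely and locally uniformly in the region $|z|<1$, $|1-z|<1$.

We first show that such kernels are unique. Suppose that $K$ is admissible and
$\int_\cL dR\,K(P,R)\cT_R=0$ for all $P$. Fix $P$, and write $\psi(R)=K(P,R)$
and $1-z=e^{-t}$. Up to a factor independent of $R$, the block $\cT_R$ is
$e^{-tR^2}$ times a power series in $e^{-t}$ starting with $1$. Bounding the
higher terms by (\ref{bound}) and using $\Im R=1/2$, we get
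\begin{equation}
I(t)\equiv\int_\cL dR\,\psi(R)e^{-tR^2}=O(e^{-3t/4}),\qquad t\ge1.
\end{equation}
So $J(k)=\int_1^\infty dt\,e^{k^2t}I(t)$ is even and holomorphic for
$\Re k^2<3/4$. For imaginary $k$ above $\cL$,
\begin{equation}
J(k)=\int_\cL dR\,\psi(R)\frac{e^{k^2-R^2}}{R^2-k^2}.
\end{equation}
When $k$ is moved down through $\cL$, the right side acquires the residue term
$i\pi\psi(k)/k$. The remaining integral is even and holomorphic in
$|\Im k|<1/2$. Hence $\psi$ is odd, which means that
\begin{equation}
e^{4\pi iPR}\sum_j\varphi_j(P)\psi_j(R)=-\sum_j\varphi_j(P)\psi_j(-R).
\end{equation}
If $K\neq0$, the field generated over $\mathbb C$ by the finitely many functions
$\psi_j(\pm R)$ then contains $e^{4\pi iPR}$ for uncountably many $P$. This is
impossible, because exponentials with rationally independent frequencies are
algebraically independent. Thus $K=0$.

Next we need one solvable case. Zamolodchikov's representation \cite{Za87} is
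\begin{equation}
\cS_P(z)=(16q)^{P^2}z^{\frac{Q^2}4-P_1^2-P_2^2}(1-z)^{\frac{Q^2}4-P_2^2-P_3^2}\,
\theta_3(\tau)^{Q^2-4\sum_iP_i^2}\,H_P(q),
\label{zam}
\end{equation}
where $q=e^{i\pi\tau}$ and $z=\theta_2^4/\theta_3^4$. Order by order in $q$,
$H_P-1$ is a sum of simple poles at $P^2=P_{m,n}^2$, where $m,n\ge1$ and
$P_{m,n}=\frac12(m\beta-n/\beta)$. Each residue contains the factor
\begin{equation}
\prod_{r,s}\prod_\pm(P_2\pm P_1+P_{r,s})(P_3\pm P_4+P_{r,s}),
\label{res}
\end{equation}
with $r=1-m,3-m,\dots,m-1$ and $s=1-n,3-n,\dots,n-1$. Consider the
momenta\footnote{Explicitly solvable blocks at special momenta of this kind
were studied in \cite{FLNO}.}
\begin{equation}
P_1=P_2=P_3=\frac1{4\beta},\qquad P_4=\frac\beta2-\frac1{4\beta}.
\label{seed}
\end{equation}
Up to signs, the four numbers $P_2\pm P_1$ and $P_3\pm P_4$ are $P_{0,0}$,
$P_{0,1}$, $P_{1,0}$ and $P_{1,1}$. So (\ref{res}) vanishes for every parity of
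$m$ and $n$, and $H_P=1$. The power of $\theta_3$ is $-1$. Since $z\to1-z$ is
$\tau\to-1/\tau$ and $\theta_3(-1/\tau)=\sqrt{-i\tau}\,\theta_3(\tau)$, a
Gaussian integral gives (\ref{fus}) with
\begin{equation}
K(P,R)=\tilde K(P,R)=16^{P^2-R^2}e^{2\pi iPR}.
\label{fourier}
\end{equation}
The duplication formula
$U(2x)=\mathrm{const}\cdot16^{x^2}\prod_{\pm,\pm}U(x\pm\frac\beta4\pm\frac1{4\beta})$,
applied to both factors of $B$, cancels all eight factors in the numerator of
$D_s$. For any $\beta$ it leaves
\begin{equation}
D_s(P)=D_t(P)=\mathrm{const}\cdot16^{-2P^2}.
\label{Dseed}
\end{equation}
Hence (\ref{sym}) also holds at (\ref{seed}).

Let $\Lambda$ be the set obtained by adding elements of
$\beta\Z+\beta^{-1}\Z$ independently to the four momenta (\ref{seed}). Two
successive substitutions (\ref{sub}) shift either $P_1$ or $P_2$ by $\pm b$ and
restore the other. The permutation $(14)(23)$ gives the same moves for $P_3$
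and $P_4$, so all of $\Lambda$ can be reached. Every external momentum $r$ met
on the way lies in $\frac1{4\beta}+\frac\beta2\Z+\frac1{2\beta}\Z$. It satisfies
$2br\notin\Z$ for both values of $b$, because $\beta^2$ is irrational.

Applying a move to the first relation in (\ref{fus}) gives the same relation at
the new momenta, with the admissible kernel
\begin{equation}
K'(P,R')=\frac1{f(P)}\sum_RK(P,R)\,g(R,R').
\label{Knew}
\end{equation}
The shifts $R'-R$ are real, so they map $\cL$ to itself and no pole is
crossed.\footnote{As a check, apply one substitution with $b=\beta$ to the pair
$(P_4,P_3)$ in (\ref{seed}), with $\sigma_1=+$ and $\sigma_2=-$. Then
$f=\cos\pi\beta P$ and $g=\frac12\,16^{R^2-R'^2}$, so (\ref{Knew}) returns
(\ref{fourier}). This is as it should be, since up to signs the step acts on
(\ref{seed}) as $(12)(34)$.} Thus $K$ exists on all of $\Lambda$. So does
$\tilde K$, since $\Lambda$ is invariant under $P_1\leftrightarrow P_3$.

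It remains to propagate (\ref{sym}). Apply the reverse move to the expansion of
$\cT'_{R'}$ in (\ref{fus}), and expand the resulting blocks $\cT_R$ using
$\tilde K$. Uniqueness gives
\begin{equation}
\check f(P)\,\tilde K'(R',P)=\sum_R\check g(R',R)\,\tilde K(R,P).
\end{equation}
If (\ref{sym}) holds before the move, then this, (\ref{adj}) and (\ref{Knew})
give
\begin{align}
\kappa\check f(P)\,D_t'(R')\tilde K'(R',P)
&=\sum_Rg(R,R')\,D_t(R)\tilde K(R,P)
=D_s(P)\sum_RK(P,R)\,g(R,R')\nonumber\\
&=\kappa\check f(P)\,D_s'(P)K'(P,R').
\end{align}
So (\ref{sym}) holds throughout $\Lambda$.

On $\Lambda$, both $G^s$ and $G^t$ are therefore equal to
\begin{equation}
\int_\cL dP\int_\cL dR\;D_s(P)K(P,R)\,\cT_R(z)\,\cS_P(\bar z),
\end{equation}
which converges absolutely by (\ref{4bound}). Now $\Lambda$ is dense in $\R^4$
and $G^s-G^t$ is entire in the momenta, so the difference vanishes identically.
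Continuity in $\beta$ then removes the restriction on $\beta^2$. We conclude
that for all $\beta>0$ and all complex momenta
\begin{equation}
G^s(z)=G^t(z),\qquad |z|<1,\quad|1-z|<1.
\label{cross}
\end{equation}

\section{The Torus One Point Function}

In this section we deduce (ii) from (\ref{cross}), following the reduction used
for the spacelike theory in \cite{HJS2}. For an insertion of momentum $P_0$ and
weight $\Delta_0$ the one point function is $U(P_0)^2Z(\tau)$, where
\begin{equation}
Z(\tau)=\frac1{|\eta(\tau)|^2}\int_\cL dP\,
\frac{\prod_\pm U(2P\pm P_0)}{B(P)}\,e^{-4\pi P^2\Im\tau}\,
H^T_P(\tau)H^T_P(-\bar\tau).
\label{torus}
\end{equation}
The reduced torus block is \cite{AGT,FL}
\begin{equation}
H^T_P(\tau)=\prod_{k\ge1}(1-q^{2k})^{2-2\Delta_0}
\sum_{Y^1}q^{2|Y^1|}\,\frac{\cN_{P_0}(1,1)}{\cN_{Q/2}(1,1)},\qquad a_1=P.
\end{equation}
Numerator and denominator involve the same weights $\xi$, so (\ref{smooth})
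holds with $\chi=0$. The series therefore converges for $|q|<1$, and is bounded
uniformly for $P\in\cL$. By (\ref{Uas}) the ratio of $U$ functions in
(\ref{torus}) is at most $e^{o(p^2)}$. Hence $Z$ is real analytic on the upper
half plane, and clearly $Z(\tau+1)=Z(\tau)$.

An identity conjectured in \cite{Po} and proved in \cite{HJS1} states that
$H^T_P(\tau)$ equals the sphere block $H_{\sqrt2P}(q)$ of (\ref{zam}), taken at
the coupling and momenta
\begin{equation}
\hat\beta=\frac\beta{\sqrt2},\qquad P_1=P_2=P_3=\frac1{4\hat\beta},\qquad
P_4=\frac{P_0}{\sqrt2}.
\label{st}
\end{equation}
The structure constants match as well. Writing $\hat U$ for $U$ at coupling
$\hat\beta$, one finds from (\ref{U}) that
$\prod_\pm\hat U(x\pm1/4\hat\beta)=\mathrm{const}\cdot2^{-x^2}U(\sqrt2x)$. Thus
$D_s(\sqrt2P)$ at (\ref{st}) depends on $P_0$ only through the factor
$2^{-P_0^2}\prod_\pm U(2P\pm P_0)$. At $P_0=Q/2$ this product is $B(P)$, and
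(\ref{st}) becomes (\ref{seed}) for the coupling $\hat\beta$. So (\ref{Dseed})
fixes the rest:
\begin{equation}
D_s(\sqrt2P)=\mathrm{const}\cdot2^{-P_0^2}\,16^{-4P^2}\,
\frac{\prod_\pm U(2P\pm P_0)}{B(P)} .
\end{equation}
The power of $\theta_3$ in (\ref{zam}) is now $-1-2\Delta_0$, and $z$ and $1-z$
carry a common power $\alpha$. Up to a nonzero constant,
\begin{equation}
G^s(z)=|z(1-z)|^{2\alpha}\,|\theta_3(\tau)|^{-2-4\Delta_0}\,|\eta(\tau)|^2\,
Z(\tau).
\end{equation}
Since $P_1=P_3$, (\ref{cross}) says that this is invariant under $z\to1-z$. Both
$|\theta_3|^2$ and $|\eta|^2$ are multiplied by $|\tau|$ under this map, and so
\begin{equation}
Z(-1/\tau)=|\tau|^{2\Delta_0}Z(\tau).
\end{equation}
We have derived this near $\tau=i$. By real analyticity it holds on the whole
upper half plane, which proves (ii).

\section{The Higher Point Functions}

In this section we prove (i). Different radial orderings about a fixed origin
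have disjoint domains of convergence. We make them overlap by moving the
origin, which is possible because (\ref{Fbound}) holds with the vacuum at the
ends of the chain.

Suppose that a permutation $\pi$ and a point $o$ satisfy
$|z_{\pi(1)}-o|<\dots<|z_{\pi(n)}-o|$. Let $G_\pi$ be (\ref{Gn}) with the
operators in this order, at the positions $z_k-o$. The allowed $o$ form an
intersection of half planes, which is connected, and the blocks are translation
invariant by the global Ward identity. So $G_\pi$ does not depend on $o$. It is
real analytic on the open set of configurations for which some $o$ exists, and
these sets cover all configurations of distinct points.

We must show that $G_\pi=G_{\pi'}$ wherever both are defined. By continuity we
may assume that the perpendicular bisectors of the pairs of points are distinct
lines. We then move $o$ across them one at a time. It is thus enough to compare
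the two orders of adjacent operators $j$ and $j+1$ near a configuration with
\begin{equation}
|z_1|<\dots<|z_j|=|z_{j+1}|<\dots<|z_n|,\qquad z_j\ne z_{j+1}.
\label{wall}
\end{equation}
Both orders converge there, after small displacements of the origin in opposite
directions. By absolute convergence we may fix all intermediate momenta other
than $a_j$.

Consider first the matrix element of the two operators between the primaries
$a_{j-1}$ and $a_{j+1}$. For $j=1$ or $j=n-1$ it is a three point function, and
is symmetric because $C$ is. Otherwise it is a four point function of
$z=z_j/z_{j+1}$, whose operators we label $1,\dots,4$. Up to a common factor
the two orders give
\begin{equation}
G^s_{1234}(z)\qquad\text{and}\qquad
|z|^{2d}\,G^s_{1324}(1/z),\qquad d=\Delta_4-\Delta_1-\Delta_2-\Delta_3 .
\label{su}
\end{equation}
We may regard the incoming primary as an operator acting on the vacuum, and
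displace the origin. Hence both integrals converge, and are real analytic, near
every point $z\ne1$ of the unit circle.

Just inside the circle and close to $z=1$, the first equals $G^t(z)$ by
(\ref{cross}). Just outside, (\ref{cross}) turns the second into
\begin{equation}
|z|^{2d}\,G^s_{2314}(1-1/z)=G^s_{3214}(1-z)=G^t(z).
\end{equation}
The first equality here holds block by block, by the affine map that exchanges
the two fused points. So the functions (\ref{su}) agree near an arc of the
circle. The circle with $z=1$ removed is connected, and they therefore agree
near all of it.

To include descendants, multiply $z_1,\dots,z_{j-1}$ by $\lambda$ and divide
$z_{j+2},\dots,z_n$ by $\lambda'$. Let $\lambda$ and $\lambda'$ range over a
thin closed annulus around the unit circle, and $z_j,z_{j+1}$ over small
neighborhoods of their values in (\ref{wall}). For a given order, one small
displacement of the origin makes all these configurations strictly ordered.
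The block is then holomorphic, and obeys (\ref{Fbound}) uniformly.

Part of this region is also correctly ordered about the original origin. There
we can expand in the levels $N$ and $N'$ of the modules $a_{j-1}$ and
$a_{j+1}$:
\begin{equation}
\cF=\lambda^{\alpha}\lambda'^{\alpha'}\sum_{N,N'\ge0}\lambda^N\lambda'^{N'}\,
\mathcal D_{NN'}\,\cF_0(z_j,z_{j+1}).
\label{laurent}
\end{equation}
Here $\cF_0$ is the block between primaries. The differential operator
$\mathcal D_{NN'}$ arises from commuting Virasoro generators through the pair,
on which $L_m$ acts as
$\sum_{k=j,j+1}\bigl(z_k^{m+1}\de_k+(m+1)\Delta(P_k)z_k^m\bigr)$. Hence
$\mathcal D_{NN'}$ depends neither on $a_j$ nor on the order of the two
operators, and the same is true of the exponents $\alpha$ and $\alpha'$.

By analytic continuation in $z_j$ and $z_{j+1}$, the function
$\lambda^{-\alpha}\lambda'^{-\alpha'}\cF$ is single valued on the annuli
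throughout the region, and (\ref{laurent}) gives its Laurent series. By
Cauchy's estimates this series converges geometrically at $\lambda=\lambda'=1$,
with the majorant (\ref{Fbound}). We may therefore multiply by the
antiholomorphic block and the structure constants, and integrate over $a_j$
term by term. (For $j=1$ or $n-1$ there is no integral.) The result is
$\sum\mathcal D_{NN'}\bar{\mathcal D}_{\bar N\bar N'}$ applied to the matrix
element between primaries, which we have shown to be the same for both orders.

The $G_\pi$ thus define a single real analytic function of $n$ distinct points,
symmetric in the pairs $(P_k,z_k)$ and entire in the $P_k$. Each block is
covariant under affine maps. The inversion $z\to1/z$ reverses the chain and
preserves the product of structure constants, so the function is M\"obius
covariant. This proves (i).

Finally we return to $\beta=1$. For real energies (\ref{U}) gives
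\begin{equation}
\log\frac{C(\frac{i\omega_1}2,\frac{i\omega_2}2,\frac{i\omega_3}2)}
{\prod_kU(i\omega_k)}
=\int_0^\infty\frac{dt}{t\sinh^2t}\Bigl[\sum_{\pm,\pm}
\sin^2\frac{(\omega_1\pm\omega_2\pm\omega_3)t}2-\sum_k\sin^2\omega_kt\Bigr].
\end{equation}
The right side is the exponent $I(\omega_1/2,\omega_2/2,\omega_3/2)$ in the
three point function of \cite{ST}. The other factors in that formula are a
constant and a normalization of each operator. Their candidate is therefore the
case $n=3$ of a local, conformally covariant system of $n$ point functions. In
particular the operator with $\omega=0$ is local with respect to all the others
in every such correlator, although it is not the identity.

We have not treated several insertions on the torus, or higher genus. Nor have
we derived the contour $\cL$ from the action (\ref{action}). Other solutions,
not analytic in the momenta, have been proposed at $c=1$ \cite{Sch,RW}, and
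crossing alone does not decide which one describes a given state of the rolling
tachyon.

\end{document}
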